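# The amplituhedron is not always a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that every tree amplituhedron $\mathcal A_{n,k,m}(Z)$ is homeomorphic to a closed ball. We disprove this. For every $k\ge3$ and every sufficiently large $m$, we construct an amplituhedron that is not a topological manifold with boundary. We also show that there is an open set of positive matrices $Z$ whose amplituhedra have no positroid tiling.

## 1. Introduction

Call a real $k\times n$ matrix of rank $k$ *nonnegative* (resp. *positive*) if all its maximal minors are $\ge0$ (resp. $>0$). The row spaces of nonnegative matrices form the totally nonnegative Grassmannian $\mathrm{Gr}_{\ge0}(k,n)$. It is divided into *positroid cells* according to which minors vanish.

A positive $(k+m)\times n$ matrix $Z$ is injective on every plane in $\mathrm{Gr}_{\ge0}(k,n)$, so it induces a map
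$$\tilde Z:\mathrm{Gr}_{\ge0}(k,n)\to \mathrm{Gr}(k,k+m).$$
The image is the *amplituhedron* $\mathcal A_{n,k,m}(Z)$ of Arkani-Hamed and Trnka [AT]. It is compact, connected and of dimension $km$.

### Previous results

Spaces defined by total positivity are expected to have the topology of convex polytopes. Rietsch and Williams [RW] proved that $(G/P)_{\ge0}$ is a CW complex. Galashin, Karp and Lam [GKL2] proved that it is a regular CW complex homeomorphic to a ball, and Bao and He [BH] extended the regularity theorem to Kac–Moody groups.

The corresponding conjecture for amplituhedra says that **$\mathcal A_{n,k,m}(Z)$ is homeomorphic to a closed ball for every positive $Z$**. See [GKL1, §1.3], [BKX, §5.3] and [L, §1.1]. It is known in the following cases:

- $k=1$, where the amplituhedron is a cyclic polytope;
- $m=1$ (Karp–Williams [KW]) and $m=2$ (Hernandez Juan [HJ]);
- $m=4$ (Lam [L], building on Even-Zohar–Lakrec–Tessler [ELT]);
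- cyclically symmetric $Z$ with $m$ even [GKL1];
- twisted Vandermonde $Z$, which includes every $Z$ with $n-k-m\le2$ (Bloch–Karp [BK], extending [BGPZ]).

Nontrivial topology was known to occur when the positivity of $Z$ is dropped [MPP]. For $m>4$, boundary components of higher degree have been reported [H].

### New results

**Theorem A.** *Let $k\ge3$, $m\ge 6k^2+8k$ and $n=m+4k$. There are a positive $(k+m)\times n$ matrix $Z$ and a point $Y\in\mathcal A=\mathcal A_{n,k,m}(Z)$ such that $\tilde Z^{-1}(Y)$ consists of exactly three points and*
$$H_i(\mathcal A,\mathcal A\setminus\{Y\};\mathbb Z)\cong\begin{cases}\mathbb Z,& i=km-2k^2+2,\\ 0,&\text{otherwise.}\end{cases}$$
*In particular, $\mathcal A$ is not a topological manifold with boundary, and so is not a ball.*

For example, some $\mathcal A_{90,3,78}(Z)$, of dimension $234$, has local homology in degree $218$.

**Theorem B.** *The matrix $Z$ in Theorem A can be chosen so that the following holds for all $Z'$ in a neighbourhood of $Z$. No family of $km$-dimensional positroid cells has pairwise disjoint images with dense union in $\mathcal A_{n,k,m}(Z')$.*

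Such families exist for $m=1,2,4$ [KW, PSW, ELT], and were conjectured to exist for all even $m$ [KWZ].

The matrices in Theorem A are special. We do not decide whether a generic amplituhedron is a ball, or whether all amplituhedra are contractible. We also leave open the case $k=2$ and the smallest $m$ for which the conjecture fails.

### Idea of the proof

We construct three nonnegative matrices with the same image $Y$, and show that $Y$ has no other preimages. Near $Y$, the amplituhedron is then the union of three pieces. The pieces lie in half-spaces $g_0\ge0$, $g_1\ge0$, $g_2\ge0$, where $g_0+g_1+g_2=0$. Any two pieces share an inward direction, but the three together meet only along a submanifold of codimension $2k^2$. The Mayer–Vietoris sequence then gives the local homology.

## 2. Preliminaries

We use four standard facts. For (P2) and (P3) see [K], and for (P4) see [P, §§16–17].

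**(P1)** Positivity is preserved by each of these operations:

- deleting a column, if at least $k$ remain;
- scaling a column by a positive number;
- replacing adjacent columns $(a,b)$ by $(a,b)G$, where $G$ has nonnegative entries and $\det G>0$.

The *twisted shift* $(c_1,\dots,c_n)\mapsto(c_2,\dots,c_n,(-1)^{k-1}c_1)$ permutes the maximal minors. A column can be inserted anywhere in a positive matrix so that it stays positive: shift, and append $\sum_{i=0}^{k-1}(-\tau)^ic_{n-i}$ for small $\tau>0$.

**(P2)** A vector in a plane belonging to $\mathrm{Gr}_{\ge0}(k,n)$ changes sign at most $k-1$ times (Gantmakher–Krein).

**(P3)** Put $\sigma_j=(-1)^{j-1}$. If $(\kappa_1,\dots,\kappa_n)$ is a positive $\ell\times n$ matrix, then the row space of $(\sigma_1\kappa_1,\dots,\sigma_n\kappa_n)$ is the kernel of a positive $(n-\ell)\times n$ matrix.

**(P4)** The positroid cell of a nonnegative matrix is determined by the ranks of its cyclic intervals of columns. Call a cyclic interval of length $k$ a *window*. In particular, a nonnegative matrix whose window minors are all positive is positive.

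Let $T_d$ be the space of homogeneous forms of degree $d$ in $\cos(x/2)$ and $\sin(x/2)$, viewed as functions of $x$. It is invariant under translation. A nonzero element has at most $d$ zeros modulo $2\pi$, counted with multiplicity. The space $T_{2d}$ consists of the trigonometric polynomials of degree at most $d$.

The curve $\gamma_d(x)=(\cos^{d-i}(x/2)\sin^i(x/2))_{i=0}^d$ satisfies
$$\det(\gamma_d(t_0),\dots,\gamma_d(t_d))=\prod_{i<j}\sin\frac{t_j-t_i}{2}>0\qquad(t_0<\dots<t_d<t_0+2\pi).\tag{1}$$

Fix $k,m,n$ as in Theorem A, and set
$$u=\gamma_{k-1},\qquad \kappa=\gamma_{3k-1},\qquad x_s=\frac{\pi s}{3k},\qquad h=\frac{\pi}{15k}.$$
We call $s=0,\dots,6k-1$ the *sites*. We have $u(x+t)=R_xu(t)$, where $R_x$ has determinant $1$ and entries in $T_{k-1}$, and $R_{2\pi}=(-1)^{k-1}I$. We identify a $k\times3k$ matrix $M$ with the function $M(x)=M\kappa(x)$, an arbitrary element of $T_{3k-1}^{\,k}$. The symbol $\equiv$ means congruence modulo $3$.

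**Lemma 1.** *Let $f\in T_{4k-2}$.*

*(a) The sum $\sum_{s\equiv r}f(x_s)$ over sites does not depend on $r$.*

*(b) If the sites $s_1<\dots<s_{4k}$ alternate in parity, then $\|f\|_\infty\le c\,\max_i(-1)^{s_i}f(x_{s_i})$, where $c>0$ depends only on $k$.*

*Proof.* (a) We are summing a trigonometric polynomial of degree less than $2k$ over $2k$ equally spaced points. The sum is $2k$ times its constant term.

(b) We have $\dim T_{4k-2}=4k-1$. By (1) and Cramer's rule, there are constants $w_i>0$ with $\sum_iw_i(-1)^{s_i}f(x_{s_i})=0$ for all $f$. So each $|f(x_{s_i})|$ is at most a constant times the stated maximum. These values determine $f$. ∎

## 3. The construction

### 3.1. A reference matrix

Let $P$ be the odd element of $\{k+1,k+2\}$. Then $P\ge5$ and $n\ge6kP$. For each site $s$, put $j_s=3+sP$. We call $j_s$ a *centre* and $j_s\pm1$ its *flanks*. All other indices in $\{1,\dots,n\}$ are *frame* indices.

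We have $\sigma_{j_s+i}=(-1)^{s+i}$. Any $k+1$ cyclically consecutive indices contain at most one centre.

Choose $t_1<\dots<t_n<t_1+2\pi$ with $t_{j_s+i}=x_s+ih$ for $|i|\le2$. This is possible because $x_{s+1}-x_s=5h$. For $s\in\mathbb Z$ and $0\le\eta<1$, define
$$e_s^\pm=u(x_s\pm h/2),\qquad p_s^\pm=\frac{u(x_s\pm h)-\eta\,u(x_s\mp h)}{1-\eta^2}.$$
Then
$$u(x_s\pm h)=p_s^\pm+\eta\,p_s^\mp.\tag{2}$$

Let $(r_1,\dots,r_n)$ have the columns
$$p_s^-,\quad e_s^-,\quad u(x_s),\quad e_s^+,\quad p_s^+$$
in positions $j_s-2,\dots,j_s+2$, and $r_j=u(t_j)$ elsewhere. By (1), this matrix is positive when $\eta=0$. Fix $0<\eta<1$ small enough that it remains positive.

### 3.2. Three nonnegative matrices

For $\alpha\in\mathbb Z/3$, put
$$\mu^\alpha(x)=\cos(kx+2\pi\alpha/3),\qquad M^\alpha(x)=\mu^\alpha(x)u(x)\in T_{3k-1}^{\,k}.$$
Then
$$(-1)^s\mu^\alpha(x_s+t)=\cos\bigl(kt+2\pi(\alpha-s)/3\bigr).\tag{3}$$
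Hence the numbers
$$b_{s,\alpha}^\pm=\cos kh-(-1)^s\mu^\alpha(x_s\pm h)$$
vanish if $s\equiv\alpha$ and are positive otherwise. The matrix
$$G_{s,\alpha}=\begin{pmatrix}1+b^-_{s,\alpha}&\eta\, b^+_{s,\alpha}\\ \eta\, b^-_{s,\alpha}&1+b^+_{s,\alpha}\end{pmatrix}$$
is therefore the identity if $s\equiv\alpha$. Otherwise it has positive entries and positive determinant.

Define signs
$$\chi_\alpha(s)=\begin{cases}0,&s\equiv\alpha,\\ (-1)^s,&s\equiv\alpha+1,\\ -(-1)^s,&s\equiv\alpha-1.\end{cases}$$
They satisfy $\sum_\alpha\chi_\alpha(s)=0$. Call $s$ *outer* for $\alpha$ if $\chi_\alpha(s)=1$, and *inner* if $\chi_\alpha(s)=-1$. The outer sites form two consecutive residue classes modulo $6$. Consequently, **the $4k$ non-outer sites alternate in parity**.

For $\varepsilon\ge0$, define $C^\alpha=(c_1^\alpha,\dots,c_n^\alpha)$ as follows.

- The frame columns are the $r_j$.
- The centre $j_s$ is $\frac32u(x_s)$ if $s\equiv\alpha$, and $0$ otherwise.
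- The two flanks of $j_s$ are the columns of
$$\bigl(p_s^-+\delta e_s^-,\ \ p_s^++\delta e_s^+\bigr)\,G_{s,\alpha},\tag{4}$$
where $\delta=\varepsilon$ if $s$ is outer for $\alpha$, and $\delta=\varepsilon^2$ otherwise.

For $\varepsilon>0$, the nonzero columns of $C^\alpha$ arise from $(r_1,\dots,r_n)$ by the operations in (P1). So they form a positive matrix.

### 3.3. The matrix $Z$

We want vectors $\kappa_j\in\mathbb R^{3k}$ such that
$$c_j^\alpha-c_j^0=\sigma_j(M^\alpha-M^0)\kappa_j\qquad\text{for all }j,\alpha.\tag{5}$$
For $\varepsilon=0$, equations (2) and (3) show that we can take $\kappa_j=\kappa(t_j)$ at centres and flanks, and $\kappa_j=0$ at frame indices. For $\varepsilon>0$ we proceed as follows.

*Centres.* Keep $\kappa_{j_s}=\kappa(x_s)$.

*Flanks.* The $2k$ rows of $M^1-M^0$ and $M^2-M^0$ are linearly independent. Indeed, suppose $f\cos kx+g\sin kx=0$ with $f,g\in T_{k-1}$. Then $f$ vanishes at the $2k$ zeros of $\sin kx$, so $f=g=0$.

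Thus $\xi\mapsto((M^1-M^0)\xi,(M^2-M^0)\xi)$ is surjective. The left side of (5) has changed by $O(\varepsilon)$, so we can solve (5) with $\kappa_j=\kappa(t_j)+O(\varepsilon)$.

*Frame indices.* Set $\kappa_j=\rho\,\kappa(t_j)$, and redefine
$$c_j^\alpha=r_j+\rho\,\sigma_jM^\alpha(t_j).$$
Here $\rho=\rho(\varepsilon)\in(0,\varepsilon^2]$ is chosen so small that the nonzero columns of each $C^\alpha$ still form a positive matrix.

Now (5) holds. For small $\varepsilon>0$ the matrix $(\kappa_j)$ is positive, since after rescaling its frame columns it is $O(\varepsilon)$-close to $(\kappa(t_j))$. By (P3), there is a positive $(k+m)\times n$ matrix $Z$ whose kernel is the row space of $(\sigma_j\kappa_j)$.

Put $\pi(C)=CZ^{\mathsf T}$, and for $\varepsilon\ge0$ put
$$C_\varepsilon(M)=\bigl(c_j^0+\sigma_j(M-M^0)\kappa_j\bigr)_{j=1}^n.$$
Then $C_\varepsilon(M^\alpha)=C^\alpha$. For small $\varepsilon>0$, the three matrices $C^\alpha$ have a common image $y$ under $\pi$, and $\pi^{-1}(y)$ is the set of all $C_\varepsilon(M)$. Let $Y$ be the row space of $y$.

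We will prove Theorems A and B for this $Z$ and $Y$, for all sufficiently small $\varepsilon>0$.

### 3.4. Some linear functionals

For a linear functional $\lambda$ on $\mathbb R^k$, write $\lambda_s=\lambda\circ R_{-x_s}$. For $N\in T_{3k-1}^{\,k}$ and fixed $t$,
$$x\longmapsto\lambda\bigl(R_{-x}N(x+t)\bigr)\quad\text{belongs to }T_{4k-2}.\tag{6}$$
So Lemma 1 applies to these functions.

Let $Q$ be the set of sublists of length $k-3$ of $(p_1^-,p_1^+,\dots,p_{6k-1}^-,p_{6k-1}^+)$. When $k=3$, it contains only the empty list. Fix also a sublist $q'$ of length $k-2$. At a given site $s$, write
$$[a,b,c]_q=\det(a,b,c,R_{x_s}q)\quad(q\in Q),\qquad [a,b]=\det(a,b,R_{x_s}q').$$
Suppose a matrix has frame columns $r_j$. By the twisted shift, any bracket of its columns, taken in increasing order from positions $j_s-2,\dots,j_s+2$, is one of its maximal minors.

Define
$$\phi^q(v)=\det(p_0^-,v,p_0^+,q),\qquad \phi=\sum_{q\in Q}\phi^q.$$
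Then $\phi_s^q(v)=[p_s^-,v,p_s^+]_q$, and $\phi(e_0^\pm)>0$. Since the vectors $p_s^\pm$ span $\mathbb R^k$,
$$\bigcap_{q\in Q}\ker\phi^q=\operatorname{span}(p_0^-,p_0^+)=\operatorname{span}(u(-h),u(h)).\tag{7}$$

Let $w(v)$ be a positive multiple of the sum of those maximal minors of $(p_0^-,v,p_0^+,p_1^-,\dots,p_{6k-1}^+)$ that involve $v$. Choose the multiple so that
$$w(p_0^\pm)<\phi(e_0^\pm).\tag{8}$$
If $v\ne0$ is column $j_s$ of a nonnegative matrix with frame columns $r_j$, then $w_s(v)>0$. Indeed, the summands are nonnegative and cannot all vanish.

Finally, for a $k\times n$ matrix $C=(c_j)$, set
$$\psi=\phi-\varepsilon w,\qquad g_\alpha(C)=\sum_s\chi_\alpha(s)\,\psi_s(c_{j_s}).$$

**Lemma 2.** *Each $g_\alpha$ factors through $\pi$. As functionals on the target of $\pi$, they satisfy $g_0+g_1+g_2=0$ and $g_\alpha(y)=0$.*

*Proof.* An element of $\ker\pi$ has the form $(\sigma_jN\kappa_j)_j$. Put $f(x)=\psi(R_{-x}N(x))$. The value of $g_\alpha$ on this element is
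$$\sum_{s\equiv\alpha+1}f(x_s)-\sum_{s\equiv\alpha-1}f(x_s),$$
which is zero by Lemma 1(a). The other claims follow from $\sum_\alpha\chi_\alpha(s)=0$ and $g_\alpha(C^\alpha)=0$. ∎

## 4. The fibre over $Y$

### 4.1. The limit $\varepsilon=0$

**Lemma 3.** *If $C_0(M)$ is nonnegative, then $M\in\{M^0,M^1,M^2\}$.*

*Proof.* At site $s$, the centre and flanks of $C_0(M)$ are
$$v=\tfrac12u(x_s)+(-1)^sM(x_s),\qquad v^\pm=p_s^\pm+\cos(kh)\,u(x_s\pm h)-(-1)^sM(x_s\pm h).$$
Fix $q$ and a sign, and put $f(x)=\phi^q(R_{-x}M(x\pm h))$. At every site,
$$0\le\phi_s^q(v^\pm)=-(-1)^sf(x_s).$$
By Lemma 1(b), $f=0$. By (7), both $M(x+h)$ and $M(x-h)$ lie in the span of $u(x-h)$ and $u(x+h)$, for every $x$. Since $k\ge3$, it follows that
$$M(x)\in\operatorname{span}(u(x-2h),u(x))\cap\operatorname{span}(u(x),u(x+2h))=\mathbb R\,u(x).$$
The first and last coordinates of $u$ are coprime forms. Hence $M=\mu u$ for some $\mu\in T_{2k}$.

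Put $a=\frac12+(-1)^s\mu(x_s)$ and $b^\pm=\cos kh-(-1)^s\mu(x_s\pm h)$. By (2),
$$v=a\,u(x_s),\qquad v^\pm=(1+b^\pm)p_s^\pm+\eta b^\pm p_s^\mp.$$
Let $D=[p_s^-,u(x_s),p_s^+]_q>0$ and $D'=[p_s^-,p_s^+]>0$. The following are all maximal minors of $C_0(M)$:
$$[p_s^-,v,p_s^+]_q=aD,\qquad [p_s^-,v^-]=\eta b^-D',\qquad [v^+,p_s^+]=\eta b^+D',$$
$$[p_s^-,v^-,v]_q=-\eta ab^-D,\qquad [v,v^+,p_s^+]_q=-\eta ab^+D.$$
They are nonnegative, so either $a=0$ or $b^-=b^+=0$.

In the first case, (3) shows that $\mu$ agrees at $x_s$ with two of the $\mu^\alpha$. In the second case, $\mu$ agrees with one of them at both points $x_s\pm h$. Summing over sites, the form $\prod_\alpha(\mu-\mu^\alpha)\in T_{6k}$ has at least $12k$ zeros with multiplicity. It is therefore zero. ∎

**Lemma 4.** *Suppose $\varepsilon_\nu\to0^+$ and the row space of each $C_{\varepsilon_\nu}(M_\nu)$ lies in $\mathrm{Gr}_{\ge0}(k,n)$. Then, along a subsequence, these matrices are nonnegative and $M_\nu$ converges to some $M^\alpha$.*

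*Proof.* Suppose $M_\nu$ is unbounded. Pass to a subsequence with $\|M_\nu\|\to\infty$ and $M_\nu/\|M_\nu\|\to N\ne0$. Some row of $C_{\varepsilon_\nu}(M_\nu)/\|M_\nu\|$ then converges, at centres and flanks, to $\sigma_jf(t_j)$, where $0\neq f\in T_{3k-1}$.

At least $3k+1$ of the intervals $[x_s-h,x_s+h]$ contain no zero of $f$. Each of them gives two sign changes for large $\nu$. This contradicts (P2).

So we may assume $M_\nu\to M$. The frame minors converge to positive numbers, so the matrices are eventually nonnegative. Then $C_0(M)$ is nonnegative, and Lemma 3 applies. ∎

### 4.2. Separation

At each site, two of the $C^\alpha$ have a zero centre. The next lemma shows that the vectors which can replace this zero lie on opposite sides of a hyperplane for the two matrices.

**Lemma 5.** *There is $\varepsilon_0>0$ with the following property. Suppose $0<\varepsilon<\varepsilon_0$, $\|M-M^\alpha\|<\varepsilon_0$, and $C_\varepsilon(M)$ is nonnegative. Let $s\not\equiv\alpha$, and let $v\ne0$ be such that $C_\varepsilon(M)$ stays nonnegative when column $j_s$ is replaced by $v$. Then*
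$$\chi_\alpha(s)\,\psi_s(v)>0.$$

*Proof.* Suppose not, and take a sequence of counterexamples with $\varepsilon\to0$ and $N=M-M^\alpha\to0$. We may assume that $\alpha$ and $s$ are fixed, that $|v|=1$, and that $v\to\bar v$. All asymptotic notation refers to this sequence.

The frame columns are $r_j+O(\varepsilon^2)$. So every bracket of columns in increasing order is $\ge-O(\varepsilon^2)$, and the same holds with $p_s^\pm$ in place of columns $j_s\pm2$. In the limit, we obtain
$$\phi_s^q(\bar v)\ge0\quad(q\in Q),\qquad w_s(\bar v)>0.\tag{9}$$

*Step 1: the flanks.* Fix $q$ and a sign, and put $f(x)=\phi^q(R_{-x}N(x\pm h))$. For any site $i$, let $v_i^\pm$ be column $j_i\pm1$ of $C_\varepsilon(M)$. Since $\kappa_{j_i\pm1}=\kappa(x_i\pm h)+O(\varepsilon)$ and $N\to0$,
$$\phi_i^q(v_i^\pm)=\phi_i^q(c^\alpha_{j_i\pm1})-(-1)^if(x_i)+o(\varepsilon).$$
The left side is $\ge-O(\varepsilon^2)$. If $i$ is not outer, then $\phi_i^q(c^\alpha_{j_i\pm1})=O(\varepsilon^2)$ by (4). Thus $(-1)^if(x_i)\le o(\varepsilon)$ at the $4k$ non-outer sites.

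These sites alternate in parity, so Lemma 1(b) gives $\|f\|_\infty=o(\varepsilon)$. Writing $v^\pm=v_s^\pm$, we conclude that
$$\phi_s^q(v^\pm)=\phi_s^q(c^\alpha_{j_s\pm1})+o(\varepsilon).\tag{10}$$

Write $G=G_{s,\alpha}$. The pair $(v^-,v^+)$ converges to $(\bar v^-,\bar v^+)=(p_s^-,p_s^+)G$.

Modulo the span of $R_{x_s}q$, use the basis $p_s^-,\ u(x_s)/\phi_s^q(u(x_s)),\ p_s^+$. The coordinate functions in this basis have the form $(A,\phi_s^q,B)$. The bracket $[\cdot,\cdot,\cdot]_q$ is the determinant in these coordinates.

*Step 2: $s$ is inner.* We have
$$-O(\varepsilon^2)\le[p_s^-,v^-,v]_q=\phi_s^q(v^-)B(v)-B(v^-)\phi_s^q(v).$$
Here $\phi_s^q(v^-)=o(\varepsilon)$ by (4) and (10), while $B(v^-)\to\eta b^-_{s,\alpha}>0$. So $\phi_s^q(v)\le o(\varepsilon)$ for every $q$. By (9),
$$\psi_s(v)\le-\varepsilon w_s(\bar v)+o(\varepsilon)<0$$
eventually. This is a contradiction.

*Step 3: $s$ is outer.* If $\phi_s(\bar v)>0$, then $\psi_s(v)>0$ eventually, a contradiction. Otherwise, (9) and (7) give
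$$\bar v=\lambda^-\bar v^-+\lambda^+\bar v^+$$
for some constants $\lambda^\pm$, not both zero. Both are nonnegative, because $[\bar v^-,\bar v]\ge0$, $[\bar v,\bar v^+]\ge0$ and $[\bar v^-,\bar v^+]>0$.

Put $z=v-\lambda^-v^--\lambda^+v^+$, so that $z\to0$. By (4) and (10), $\phi_s^q(v^\pm)=O(\varepsilon)$. Expanding along the middle coordinate gives
$$-O(\varepsilon^2)\le[v^-,v,v^+]_q=[v^-,z,v^+]_q=(\det G+o(1))\,\phi_s^q(z)+O(\varepsilon|z|).$$
Hence $\phi_s^q(z)\ge-o(\varepsilon)$ for every $q$, and so $\psi_s(z)\ge-o(\varepsilon)$. Together with (10), this yields
$$\psi_s(v)\ge\lambda^-\psi_s(c^\alpha_{j_s-1})+\lambda^+\psi_s(c^\alpha_{j_s+1})-o(\varepsilon).$$
By (4), the vectors $c^\alpha_{j_s\pm1}$ are fixed positive combinations of the two vectors $p_s^\pm+\varepsilon e_s^\pm$. Moreover,
$$\psi_s(p_s^\pm+\varepsilon e_s^\pm)=\varepsilon\bigl(\phi(e_0^\pm)-w(p_0^\pm)\bigr)+O(\varepsilon^2).$$
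By (8), $\psi_s(v)>0$ eventually. This is again a contradiction. ∎

**Proposition 6.** *For all sufficiently small $\varepsilon>0$, the fibre $\tilde Z^{-1}(Y)$ consists of the three row spaces of $C^0,C^1,C^2$.*

*Proof.* These row spaces are distinct, since the matrices have different zero columns. Every point of the fibre is the row space of some $C_\varepsilon(M)$. By Lemma 4, once $\varepsilon$ is small, each such matrix is nonnegative and has $\|M-M^\alpha\|<\varepsilon_0$ for some $\alpha$.

Apply Lemma 5 to the centres of this matrix. Every term of $g_\alpha(C_\varepsilon(M))$ is nonnegative, and a term with $s\not\equiv\alpha$ vanishes only if its centre does. By Lemma 2, the sum is zero.

So all $4k$ centres with $s\not\equiv\alpha$ vanish. Thus $M-M^\alpha\in T_{3k-1}^{\,k}$ vanishes at $4k$ points, and $M=M^\alpha$. ∎

## 5. The local structure

Fix $\varepsilon<\varepsilon_0$ for which Proposition 6 holds. Let $J_\alpha=\{j_s:s\not\equiv\alpha\}$ be the set of zero columns of $C^\alpha$.

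For a matrix $C$ and $j\in J_\alpha$, the $k$ window minors through $j$ are linear functionals of column $j$. Their coefficients depend only on non-centre columns. Let $\Gamma_j(C)\subset\mathbb R^k$ be the cone on which these $k$ functionals are nonnegative.

**Lemma 7.** *For a sufficiently small closed ball $B_\alpha$ about $C^\alpha$, and every $C\in B_\alpha$, the following hold.*

*(a) $C$ is nonnegative if and only if $c_j\in\Gamma_j(C)$ for all $j\in J_\alpha$. The inequalities defining $\Gamma_j(C)$ can be satisfied strictly.*

*(b) For $j_s\in J_\alpha$, the functional $\chi_\alpha(s)\psi_s$ is positive on $\Gamma_{j_s}(C)\setminus\{0\}$.*

*(c) The $k$ functionals defining $\Gamma_j(C)$ are independent. If $C$ is nonnegative, its positroid cell is determined by which window minors vanish.*

*Proof.* (a) Fix the columns outside $J_\alpha$. They form a positive matrix if $B_\alpha$ is small. The choices of the remaining columns that make all window minors positive form a product $O$ of open convex cones.

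By (P4), the choices giving a positive matrix form an open and closed subset of $O$. By (P1), this subset is nonempty, so it is all of $O$. Taking closures gives sufficiency. Necessity is clear.

(b) For $C=C^\alpha$, this follows from (a) and Lemma 5 with $M=M^\alpha$. It persists for nearby $C$ by compactness of the unit sphere.

(c) By (b), the cone contains no line. So the functionals are independent. By (P4), it remains to determine the ranks of cyclic intervals.

An interval of length greater than $k$ contains at least $k$ columns outside $J_\alpha$, so it has rank $k$. An interval of length $r\le k$ that misses $J_\alpha$ has rank $r$. If such an interval contains some $j\in J_\alpha$, its other $r-1$ columns are independent. Their span is the common kernel of the $k-r+1$ independent functionals given by the windows containing the interval. So these window minors determine its rank. ∎

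Let $V$ be the space of $k\times(k+m)$ matrices. Let $\mathcal L_\alpha$ be the space of $k\times n$ matrices whose columns in $J_\alpha$ vanish, and put $L_\alpha=\pi(\mathcal L_\alpha)\subset V$.

**Lemma 8.** *We have $L_\alpha+L_\beta=V$ for $\alpha\ne\beta$. The intersection $L=L_0\cap L_1\cap L_2$ has codimension $2k^2$ in $V$.*

*Proof.* The space $L_\alpha$ consists of the matrices with rows in $E_\alpha$, where $E_\alpha\subset\mathbb R^{k+m}$ is spanned by the $n-4k=m$ columns of $Z$ outside $J_\alpha$. So $E_\alpha$ has codimension $k$.

For $f\in T_{k-1}$, consider the functional on $\mathbb R^n$ given by
$$\tau_{\alpha,f}(z)=\sum_s\chi_\alpha(s)f(x_s)z_{j_s}.$$
It vanishes on $\ker Z$ by Lemma 1(a), so it descends to $\mathbb R^{k+m}$. There it annihilates $E_\alpha$. Since $f\mapsto\tau_{\alpha,f}$ is injective, these functionals make up the whole annihilator of $E_\alpha$.

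A relation $\sum_\alpha\tau_{\alpha,f_\alpha}=0$ says that any two of the $f_\alpha$ agree at the $2k$ points $x_s$ of one residue class. This is equivalent to $f_0=f_1=f_2$. So the three annihilators meet pairwise in $0$, and their sum has dimension $2k$. ∎

## 6. Proof of Theorem A

Let $X\subset V$ be the set of rank-$k$ matrices with row space in $\mathcal A$. The map $X\to\mathcal A$ is a locally trivial bundle with fibre $GL_k(\mathbb R)$. Hence
$$H_i(\mathcal A,\mathcal A\setminus\{Y\})\cong H_{i+k^2}(X,X\setminus\{y\}).\tag{11}$$

Take the balls $B_\alpha$ disjoint, and put
$$X_\alpha=\pi\bigl(\{C\in B_\alpha:C\text{ is nonnegative}\}\bigr),\qquad X_S=\bigcap_{\alpha\in S}X_\alpha.$$
These are compact semialgebraic sets containing $y$. For any set $W$ containing $y$, write $h_*(W)=H_*(W,W\setminus\{y\})$.

**The three pieces cover a neighbourhood of $y$ in $X$.** Suppose $\pi(C_\nu)\to y$, where each $C_\nu$ has row space in $\mathrm{Gr}_{\ge0}(k,n)$. Along a subsequence, these row spaces converge to a plane on which $Z$ is injective. Then $C_\nu$ converges, and by Proposition 6 its limit is some $C^\alpha$. This proves the claim. It also shows that the nonnegative preimages in $B_\alpha$ of points close to $y$ are close to $C^\alpha$.

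**The triple intersection.** By Lemma 7, $g_\alpha\ge0$ on $X_\alpha$, with equality only at points of $L_\alpha$. Since $g_0+g_1+g_2=0$, we get $X_{012}\subset L$.

Conversely, every matrix in $\mathcal L_\alpha\cap B_\alpha$ is nonnegative. So $X_\alpha$ contains a neighbourhood of $y$ in $L_\alpha$. Thus $X_{012}$ is a neighbourhood of $y$ in $L$. By Lemma 8,
$$h_*(X_{012})\text{ is }\mathbb Z\text{ in degree }k(k+m)-2k^2\text{ and zero otherwise.}\tag{12}$$

**The other intersections.** We claim that $h_*(X_S)=0$ when $S$ has one or two elements. We use an inward push, as in [L, Lemma 3.4].

Choose $\alpha\ne\beta$ with $\alpha\in S\subset\{\alpha,\beta\}$, and a site $s\equiv\beta$. Then $j_s\in J_\alpha\setminus J_\beta$. Let $\Lambda$ be a matrix whose only nonzero column is column $j_s$, chosen to satisfy the inequalities of $\Gamma_{j_s}(C^\alpha)$ strictly.

By Lemma 7(a), adding $t\Lambda$ for small $t\ge0$ preserves nonnegativity near $C^\alpha$. It also does so near $C^\beta$, where column $j_s$ does not enter the conditions. Hence there are a neighbourhood $U$ of $y$ in $X_S$ and a number $t_0>0$ such that
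$$x+t\pi(\Lambda)\in X_S\qquad(x\in U,\ 0\le t\le t_0).$$
By Lemma 7(b), $g_\alpha(x+t\pi(\Lambda))>0$ for $t>0$. So these points differ from $y$.

The inclusion $(U,U\setminus\{y\})\to(X_S,X_S\setminus\{y\})$ is therefore homotopic, as a map of pairs, to a map into $X_S\setminus\{y\}$. It induces zero on homology. It also induces an isomorphism, by excision. This proves the claim.

**Conclusion.** The sets $X_\alpha$ can be triangulated simultaneously with $y$ as a vertex [BCR, Theorem 9.2.1]. So their local homology groups satisfy Mayer–Vietoris. The claim gives $h_*(X_0\cup X_1)=0$, and then
$$h_i(X)=h_i(X_0\cup X_1\cup X_2)\cong h_{i-1}(X_{02}\cup X_{12})\cong h_{i-2}(X_{012}).$$
By (11) and (12), the local homology of $\mathcal A$ at $Y$ is $\mathbb Z$ in degree $km-2k^2+2$ and zero otherwise.

The space $\mathcal A$ is connected and contains an open subset of $\mathrm{Gr}(k,k+m)$, namely the image of the positive matrices. If it were a manifold with boundary, its local homology would therefore vanish in all degrees other than $km$. Since $km-2k^2+2\ne km$, it is not such a manifold. ∎

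**Remark.** For $(k,m,n)=(3,78,90)$, the nodes $t_j$ are equally spaced on the circle. Rescaling the columns of $Z$ by positive numbers does not change $\mathcal A$. After we undo the factor $\rho$, the row space of $Z$ converges as $\varepsilon\to0$ to the space of trigonometric polynomials of degree at most $40$, evaluated at these nodes. So counterexamples occur arbitrarily close to the cyclically symmetric matrix, whose amplituhedron is a ball by [GKL1].

## 7. Proof of Theorem B

There are finitely many families of positroid cells. So if the theorem fails, a single family $\mathcal F$ of $km$-dimensional cells has disjoint images with dense union for each member of a sequence $Z_\nu\to Z$.

Let $K$ be the union of the closures of the cells in $\mathcal F$. By compactness, $\tilde Z_\nu(K)=\mathcal A_{n,k,m}(Z_\nu)$. Passing to the limit gives $\tilde Z(K)=\mathcal A$.

The set $K$ contains at least two of the three points over $Y$. Otherwise $X$ would coincide near $y$ with a single $X_\alpha$, which is impossible because $h_*(X_\alpha)=0\ne h_*(X)$. So there are $\alpha\ne\beta$ and $\Pi,\Pi'\in\mathcal F$ whose closures contain the row spaces of $C^\alpha$ and $C^\beta$, respectively.

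**The two cells are distinct.** Suppose $\Pi=\Pi'$. The window minors through the centres $j_s$ with $s\equiv\beta$ are positive at $C^\beta$, hence positive on $\Pi$. Of the $4k^2$ window minors through $J_\alpha$, at most $2k^2$ can then vanish on $\Pi$. By Lemma 7, $\Pi$ has codimension at most $2k^2$. But its codimension is $k(n-k)-km=3k^2$.

**Their images meet.** Choose a nonnegative matrix in $B_\alpha$ with row space in $\Pi$. Let $\xi$ be the vector of its window minors through $J_\alpha$.

For $D\in\mathcal L_\alpha$ near $C^\alpha$ and $t$ near $0$, let $F(D,t)$ be the matrix that agrees with $D$ outside $J_\alpha$ and has these window minors equal to $t\xi$. By Lemma 7, $F$ is well defined and smooth, $F(D,0)=D$, and $F(D,t)$ represents a point of $\Pi$ for small $t>0$. Define $F'(D',t)$ in the same way for $\beta$ and $\Pi'$.

Consider the equation
$$F(D,t)\,Z'^{\,\mathsf T}=F'(D',t)\,Z'^{\,\mathsf T}.$$
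It holds at $(D,D',t,Z')=(C^\alpha,C^\beta,0,Z)$. At that point, the derivative of the difference of the two sides with respect to $(D,D')$ is surjective, because $L_\alpha+L_\beta=V$.

By the implicit function theorem, the equation has a solution near $(C^\alpha,C^\beta)$ for every $(t,Z')$ near $(0,Z)$. Take $t>0$ small and $Z'=Z_\nu$ with $\nu$ large. Then the images of $\Pi$ and $\Pi'$ under $\tilde Z_\nu$ meet, a contradiction. ∎

## References

- [AT] N. Arkani-Hamed, J. Trnka, *The amplituhedron*, J. High Energy Phys. 2014, no. 10, 030.
- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [BGPZ] P. Blagojević, P. Galashin, N. Palić, G. Ziegler, *Some more amplituhedra are contractible*, Selecta Math. 25 (2019), article 8.
- [BH] H. Bao, X. He, *Product structure and regularity theorem for totally nonnegative flag varieties*, Invent. Math. 237 (2024), 1–47.
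- [BK] A. Bloch, S. Karp, *Gradient flows, adjoint orbits, and the topology of totally nonnegative flag varieties*, Comm. Math. Phys. 398 (2023), 1213–1289.
- [BKX] G. Barkley, S. Karp, K. Xie, *From amplituhedra to flagtopes*, arXiv:2610.37017.
- [ELT] C. Even-Zohar, T. Lakrec, R. Tessler, *The amplituhedron BCFW triangulation*, Invent. Math. 239 (2025), 1009–1138.
- [GKL1] P. Galashin, S. Karp, T. Lam, *The totally nonnegative Grassmannian is a ball*, Adv. Math. 397 (2022), 108123.
- [GKL2] P. Galashin, S. Karp, T. Lam, *Regularity theorem for totally nonnegative flag varieties*, J. Amer. Math. Soc. 35 (2022), 513–579.
- [H] *Amplituhedra across m: a map of the known and unknown*, handout, math.ucdavis.edu/~mshermanbennett/ATOP-handout.pdf.
- [HJ] Hernandez Juan, *Topology of amplituhedra*, Hexagon preprint 2611.01219 (2026), as reported in [L].
- [K] S. Karp, *Sign variation, the Grassmannian, and total positivity*, J. Combin. Theory Ser. A 145 (2017), 308–339.
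- [KW] S. Karp, L. Williams, *The m=1 amplituhedron and cyclic hyperplane arrangements*, Int. Math. Res. Not. 2019, 1401–1462.
- [KWZ] S. Karp, L. Williams, Y. Zhang, *Decompositions of amplituhedra*, Ann. Inst. Henri Poincaré D 7 (2020), 303–363.
- [L] T. Lam, *The amplituhedron is a ball*, arXiv:2612.04015.
- [MPP] Y. Mandelshtam, D. Pavlov, E. Pratt, *Combinatorics of m=1 Grasstopes*, 2025.
- [P] A. Postnikov, *Total positivity, Grassmannians, and networks*, arXiv:math/0609764.
- [PSW] M. Parisi, M. Sherman-Bennett, L. Williams, *The m=2 amplituhedron and the hypersimplex: signs, clusters, triangulations, Eulerian numbers*, arXiv:2104.08254.
- [RW] K. Rietsch, L. Williams, *The totally nonnegative part of G/P is a CW complex*, Transform. Groups 13 (2008), 839–853.
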